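# The periods of a Hamiltonian surface homeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Franks and Handel proved that a non-trivial Hamiltonian diffeomorphism of a closed surface, with at least three fixed points in the case of the sphere, has periodic points of arbitrarily high period. We show that the set of periods is always $\{1\}\cup\{q,q+1,q+2,\dots\}$ for some $q\ge2$, even for homeomorphisms. For diffeomorphisms we give a sharp lower bound for the number of orbits of each period. We also classify the sets of periods when the Hamiltonian hypothesis is dropped. The examples proving sharpness have exactly quadratic growth of periodic orbits, which confirms a conjecture on perturbations of integrable annulus maps.

## 1. Introduction

Throughout, $S$ is a closed connected oriented surface and *period* means least period. We write $\operatorname{Per}(F)$ for the set of periods of $F$, and $N_n(F)\le\infty$ for the number of orbits of period $n$.

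For a bounded open interval $J$, let $\Phi(n,J)$ be the number of reduced fractions in $J$ with denominator $n$. If $\varphi$ is Euler's function, Möbius inversion gives
$$\Phi(n,J)=(|J|+o(1))\,\varphi(n).\tag{1}$$
Put $\Phi_q(n)=\Phi(n,(0,1/q))$. This number is positive exactly when $n>q$.

Let $I=(F_t)$ be an isotopy from the identity to a homeomorphism $F$. Write $I(x)$ for the path $t\mapsto F_t(x)$, and $I^n(x)$ for the concatenated path from $x$ to $F^n(x)$. The rotation vector $\operatorname{rot}_I(\nu)\in H_1(S;\mathbb R)$ of an invariant probability measure $\nu$ is defined by
$$\langle[\beta],\operatorname{rot}_I(\nu)\rangle=\int_S\Big(\int_{I(x)}\beta\Big)\,d\nu(x)$$
for closed 1-forms $\beta$. For a periodic point $z$, we define $\operatorname{rot}_I(z)$ using the uniform measure on its orbit. Rotation vectors do not depend on $I$ in genus at least two. On the torus they depend only on the lift of $F$ determined by $I$. The intersection form is denoted by $\wedge$.

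We call $F$ *conservative* if it is isotopic to the identity and preserves a Borel probability measure $\mu$ of full support. It is *Hamiltonian* if moreover $\operatorname{rot}_I(\mu)=0$ for some $I$.

### Previous results

* Franks and Handel [FH] proved the theorem quoted in the abstract. They also showed that *some iterate* of $F$ has all sufficiently large periods. They obtained this for $F$ itself when $F$ is not isotopic to the identity relative to its fixed point set.
* Le Calvez [L2] extended their theorem to Hamiltonian homeomorphisms, and to homeomorphisms of the sphere without wandering points. He obtained finer results on contractible orbits when the contractible fixed points lie in a disk. In [L3] he characterized the non-wandering homeomorphisms with finitely many periodic points.
* Guihéneuf, Le Calvez and Passeggi [GLP], and independently Prasad [P], proved that the periods of a conservative $F\ne\mathrm{id}$ are unbounded in genus at least two whenever $\operatorname{rot}(\mu)$ is a real multiple of an integral class.
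* Asaoka and Shibata [AS, Proposition 2.1] showed, in positive genus, that a non-wandering homeomorphism with zero entropy and unbounded periods has an iterate with all large prime periods.
* Quadratic lower bounds for the number of orbits of period at most $L$ are known; see [LWY] for the annulus and [Al] for the sphere. In [AHO] it is conjectured that integrable systems, including (following Knieper) integrable annulus maps, can be perturbed to have exactly quadratic growth.

### New results

**Theorem A.** *Let $F\neq\mathrm{id}$ be either a Hamiltonian homeomorphism of a surface of genus at least one, or an orientation-preserving homeomorphism of $S^2$ with no wandering points and at least three fixed points. Then there is an integer $q\ge2$ such that*
$$\operatorname{Per}(F)=\{1\}\cup\{q,q+1,q+2,\dots\}.$$
*Moreover $N_n(F)\ge\Phi_q(n)$ for every $n$. If $F$ is a $C^1$ diffeomorphism, then*
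$$N_n(F)\ge2\Phi_q(n)=\big(2/q+o(1)\big)\varphi(n)$$
*for all $n$ with at most one exception.*

So a point of period $k>1$ forces every period larger than $k$. In particular, period two implies all periods.

**Theorem B.** *Let $S$ have genus at least one.*

1. *Let $F$ be conservative and have a fixed point (this is automatic in genus at least two). Then either $\operatorname{Per}(F)=\{1\}$, or the conclusions of Theorem A hold, or $\liminf_n\frac1n\log N_n(F)>0$. In particular, $\operatorname{Per}(F)$ is $\{1\}$ or is cofinite.*
2. *Every cofinite set of positive integers containing $1$ is the set of periods of a smooth area-preserving diffeomorphism of $S$ isotopic to the identity.*

Part 1 upgrades the conclusion of [GLP] and [P] from unbounded periods to all large periods. Part 2 shows that gaps do occur without the Hamiltonian hypothesis.

Say that a diffeomorphism or flow has *exactly quadratic growth* if its periodic orbits and their iterates are all nondegenerate, and the number of simple periodic orbits of period at most $L$ lies between $cL^2$ and $CL^2$ for large $L$, where $0<c<C<\infty$.

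**Theorem C.**

1. *For every $S$, $q\ge2$ and $\varepsilon>0$, there is a smooth Hamiltonian diffeomorphism $F$ as in Theorem A, with this value of $q$, such that $N_n(F)\le2\Phi_q(n)+\varepsilon\varphi(n)$ for all $n>q$, and $N_n(F)=2\Phi_q(n)$ for every prime $n>q$.*
2. *Every smooth map $(x,y)\mapsto(x+\rho(y),y)$ of $\mathbb R/\mathbb Z\times[0,1]$ is a $C^\infty$ limit of area-preserving diffeomorphisms with exactly quadratic growth.*
3. *Every $S$ carries a smooth Hamiltonian diffeomorphism with exactly quadratic growth. There is also a smooth strictly convex hypersurface in $\mathbb R^4$ whose Reeb flow has exactly quadratic growth.*

By part 1, every set of periods allowed by Theorem A occurs, and the bound $2\Phi_q(n)$ is optimal. Part 2 proves the annulus statement conjectured in [AHO]. We do not address the version for Riemannian geodesic flows.

**Sources of the methods.** Annular covers and the flux argument come from [FH, §5]. They are combined with maximal isotopies in [GLP]. The chain argument in §3 follows Franks [F1, F2], and §4 uses Thurston's theory in the manner of Llibre and MacKay [LM]. We take the existence of one non-fixed periodic point from [FH, L2]. The new step for Theorem A is to build an annular cover from an arbitrary periodic orbit, without passing to an iterate, so that periods are controlled exactly.

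## 2. Quoted results

**(Q1)** [L2, L1]. A map as in Theorem A has a periodic point that is not fixed. If $S=T^2$ and $\operatorname{rot}_I(\mu)=0$, it has a fixed point $x$ with $I(x)$ contractible.

**(Q2)** [BCL]. Let $\operatorname{Fix}(I)$ be the set of points fixed by every $F_t$. For every isotopy $I_0$ from the identity to $F$ there is another one, $I$, such that $\operatorname{Fix}(I_0)\subset\operatorname{Fix}(I)$ and no $x\in\operatorname{Fix}(F)\setminus\operatorname{Fix}(I)$ has $I(x)$ contractible in $S\setminus\operatorname{Fix}(I)$. Such an isotopy is called *maximal*.

**(Q3)** Brouwer's lemma; see [F1, Proposition 1.3]. If an orientation-preserving homeomorphism of the plane has a non-fixed periodic point, then some simple closed curve has fixed point index $1$. In particular there is a fixed point.

**(Q4)** [F3]. Let $\tilde F$ lift a torus homeomorphism isotopic to the identity. Its rotation set is the convex set of rotation vectors of invariant measures. If $v\in\mathbb Z^2$ and $v/n$ lies in the interior of this set, then $\tilde F^n(x)=x+v$ for some $x$.

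**(Q5)** [Le, Théorème C]; see also [GGL]. Let $F$ be isotopic to the identity in genus at least two. If ergodic measures $\nu_1,\nu_2$ satisfy $\operatorname{rot}(\nu_1)\wedge\operatorname{rot}(\nu_2)\ne0$, then each $\operatorname{rot}(\nu_i)$ is a limit of rotation vectors of periodic orbits.

**(Q6)** [Th, AF, Bo]. Relative to a finite invariant set $P$ with $\chi(S\setminus P)<0$, an orientation-preserving homeomorphism $F$ is isotopic to a Thurston normal form $f$. This map permutes finitely many disjoint reducing curves in $S\setminus P$ and annuli around them. Its return map to each complementary piece is periodic or pseudo-Anosov. An $f$-invariant pseudo-Anosov piece contains at least $\lambda^n$ interior non-singular orbits of period $n$ for all large $n$, where $\lambda>1$. These give distinct orbits of $F$ with the same periods.

**(Q7)** Boundary extensions; see [FH, §§4–5] and [GLP, §§2.3–2.4]. Let $U$ be a component of $S\setminus\operatorname{Fix}(I)$, and let $\tilde f$ be the lift of $F|_U$ to the universal cover determined by $I|_U$.

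* If $\pi_1(U)$ is non-abelian, then $U$ has a complete hyperbolic metric whose limit set is the whole circle at infinity. The map $\tilde f$ extends by the identity to that circle.
* Suppose an isolated annular end of $U$ accumulates in $S$ on more than one point. Then it can be compactified by a circle of prime ends. The map $F$ extends by the identity to this circle, and the lift determined by $I$ has translation number zero there.

The second statement is local at the end. It holds because $\operatorname{diam}I(x)\to0$ as $x\to\operatorname{Fix}(I)$, and arcs that are small in $S$ are also small in the prime end compactification.

## 3. One periodic orbit forces all larger periods

**Proposition 1.** *Let $I$ be a maximal isotopy for $F$. Assume that $X=\operatorname{Fix}(I)$ is non-empty, and has at least three points if $S=S^2$. Let $z\notin X$ have period $q$. Assume one of the following:*

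*(a) $F$ preserves a probability measure $\mu$ of full support, and $\operatorname{rot}_I(z)\wedge\operatorname{rot}_I(\mu)=0$;*

*(b) $S=S^2$ and $F$ has no wandering points.*

*Then $N_n(F)\ge\Phi_q(n)$ for all $n$. If $F$ is a $C^1$ diffeomorphism, then $N_n(F)\ge2\Phi_q(n)$ for all $n$ with at most one exception.*

**Proof.**

**Step 1: the annular cover.** Let $U$ be the component of $S\setminus X$ containing $z$. It is preserved by the isotopy. Since $U$ is non-compact, its universal cover $\tilde U$ is a plane and its deck group $G$ is free.

The lift $\tilde f$ determined by $I|_U$ commutes with $G$. It has no fixed point by maximality, and hence no periodic point by (Q3). So for a lift $\tilde z$ of $z$ we have $\tilde f^q(\tilde z)=g\tilde z$ with $g\ne1$. The centralizer of $g$ in $G$ is infinite cyclic. Choose its generator $T$ so that
$$\tilde f^q(\tilde z)=T^m\tilde z,\qquad m\ge1 .$$
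Then $\operatorname{rot}_I(z)=\frac mq[T]$, where $[T]\in H_1(S;\mathbb R)$ is the class of $T$.

Let $\hat A=\tilde U/\langle T\rangle$, an open annulus. Let $\pi:\hat A\to U$ be the covering map and $\hat f$ the induced homeomorphism of $\hat A$.

**Step 2: the ends.** Call an end of $\hat A$ a *circle end* if it can be compactified by a circle so that $\tilde f$ extends by the identity to the line covering that circle. Call it a *puncture* if $\pi$ maps a neighbourhood of it homeomorphically onto a punctured disk around an isolated point of $X$. We claim that each end is of one of these types, and that at least one is a circle end.

An isolated annular end of $U$ accumulates on a continuum in $X$. If the continuum is a point, the end is a punctured disk around that point. Otherwise the second part of (Q7) applies.

If $G$ is cyclic, then $\hat A=U$ and this observation handles both ends. They cannot both be punctures, since then $S=S^2$ and $X$ would have only two points.

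If $G$ is not cyclic, use the metric in (Q7). When $T$ is hyperbolic, both ends are circle ends. When $T$ is parabolic, one end is a circle end and the other is a cusp. A neighbourhood of the cusp projects homeomorphically onto a neighbourhood of an isolated annular end of $U$, so the observation applies again. This proves the claim.

Let $A$ be $\hat A$ with its circle ends compactified, and let $\tilde A$ be its universal cover. Fix a reduced fraction $p/n\in(0,1/q)$ and put
$$h=\hat f^{\,n},\qquad \tilde h=T^{-p}\tilde f^{\,n}.$$
Let $K\subset A$ be the projection of $\operatorname{Fix}(\tilde h)$. It is a union of periodic orbits of $\hat f$. It misses $\partial A$, because $\tilde h=T^{-p}$ on $\partial\tilde A$.

If $K$ is infinite, it contains infinitely many orbits. In Steps 3–5 we assume that $K$ is finite, possibly empty. Then $A'=A\setminus K$ is connected and $h$-invariant.

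**Step 3: there is no trapping region.** *We claim that if $W\subset A'$ is non-empty and open and $h(\overline W)\subset W$, with closure taken in $A'$, then $W=A'$.*

Suppose $W\ne A'$. Since $h$ is onto, $\overline W\ne A'$. By connectedness, the open set $h^{-1}(W)\setminus\overline W$ is non-empty. Let $\chi$ be the indicator function of $W$, viewed on $\hat A$. Then $\chi\circ h-\chi\ge0$, and this function equals $1$ on a non-empty open set.

No fixed point of $h$ lies in $\overline W\setminus W$. Hence $\chi$ is constant near each boundary circle. Choose a smooth function $u$ on $\hat A$ that is constant near each end and agrees with $\chi$ near each boundary circle.

The bounded function $\chi-u$ vanishes outside the union of a compact set and, if there is a puncture, a neighbourhood of the puncture on which $\pi$ is injective. Therefore
$$w(x)=\sum_{\pi(\hat x)=x}(\chi-u)(\hat x)$$
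is a bounded Borel function on $U$. Since $du$ has compact support, summing it over the sheets of $\pi$ gives a smooth closed 1-form $\beta=\pi_*du$ with compact support in $U$. Extend $w$ and $\beta$ by zero to $S$.

The map $h$ sends the fibre over $x$ bijectively to the fibre over $F^n(x)$. The integral of $\beta$ along a path is the sum of the integrals of $du$ along its lifts. Thus
$$c(x):=\sum_{\pi(\hat x)=x}\big(\chi(h\hat x)-\chi(\hat x)\big)=w(F^nx)-w(x)+\int_{I^n(x)}\beta .\tag{2}$$
Here $c\ge0$ on $S$, and $c\ge1$ on a non-empty open set.

In case (a), integrating (2) gives
$$0<\int c\,d\mu=n\,\langle[\beta],\operatorname{rot}_I(\mu)\rangle .$$
Let $\Delta$ be the difference of the values of $u$ at the two ends. For every closed 1-form $\alpha$ on $S$,
$$\int_S\beta\wedge\alpha=\int_{\hat A}du\wedge\pi^*\alpha=\pm\Delta\,\langle[\alpha],[T]\rangle .$$
So $[\beta]$ is Poincaré dual to a multiple of $[T]$. Hence $\langle[\beta],\operatorname{rot}_I(\mu)\rangle$ is a multiple of $\operatorname{rot}_I(z)\wedge\operatorname{rot}_I(\mu)=0$, a contradiction.

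In case (b), $\beta$ is exact, so (2) shows that the Birkhoff sums of $c$ under $F^n$ are bounded. But recurrent points of $F$ are dense, and they are also recurrent for $F^n$. At such a point in the open set where $c\ge1$, the sums tend to infinity. This is again a contradiction.

**Step 4: $K$ contains a fixed point of $h$ of positive index.** Let $\tilde A'=\tilde A\setminus\operatorname{Fix}(\tilde h)$. Choose a Riemannian metric on $A'$ whose lift satisfies
$$d(x,\tilde hx)\ge1\qquad(x\in\tilde A').\tag{3}$$
To do so, take a locally finite cover of $A'$ by relatively compact open disks or half-disks $D_j$ whose lifts are disjoint from their $\tilde h$-images. Shrink it to a cover by compact sets $C_j\subset D_j$. Then multiply any metric by a function so large that $d(C_j,A'\setminus D_j)\ge1$ for all $j$.

A *chain* is a sequence $x_0,\dots,x_k$, with $k\ge1$, such that $d(hx_i,x_{i+1})<1$ for all $i$. Chains for $\tilde h$ are defined likewise, and every chain in $A'$ lifts to one in $\tilde A'$. The set $W$ of endpoints of chains starting at a given point is non-empty and open, and $h(\overline W)\subset W$. By Step 3, there is a chain from any point of $A'$ to any other.

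Take $b\in\partial\tilde A$. Then
$$\tilde h(b)=T^{-p}b,\qquad \tilde h^q(\tilde z)=T^r\tilde z,\quad\text{where } r=mn-pq>0 .$$
In particular $b,\tilde z\in\tilde A'$. There are chains from $b$ to some $T^i\tilde z$ and from $\tilde z$ to some $T^jb$. Inserting a long orbit segment of $T^i\tilde z$ gives a chain from $b$ to $T^sb$, where $s=i+j+lr>0$ for a large $l$. Concatenating $p$ translates of this chain leads to $T^{ps}b$, and $s$ iterates of $\tilde h$ then lead back to $b$.

We thus have a closed chain $x_0,\dots,x_k=x_0$ in $\tilde A'$, with $k\ge2$ by (3). After a small perturbation, $x_0,\dots,x_{k-1}$ are distinct interior points.

Join $\tilde hx_i$ to $x_{i+1}$ by smooth paths in the interior of $\tilde A'$, defined on $[0,1]$ and of speed less than $1$. By general position in dimension two, we may assume that the $k$ moving points are distinct at each time. Extend their velocities to a time-dependent vector field of norm less than $1$, compactly supported in the interior of $\tilde A'$. Its time-one map $\psi$ moves every point less than $1$ and satisfies $\psi\tilde hx_i=x_{i+1}$.

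By (3), $\psi\tilde h$ has the same fixed points as $\tilde h$ in the plane $\tilde U$, and the two maps agree near those points. These fixed points form a closed discrete set. Since $\psi\tilde h$ has a non-fixed periodic point, (Q3) gives a fixed point of positive index. In particular $K\ne\emptyset$.

**Step 5: a second orbit.** Suppose that $F$ is a $C^1$ diffeomorphism. If $A$ has a puncture, blow it up using the derivative of $F$, and let $\theta$ be the translation number of $\tilde f$ on the new boundary line. This number does not depend on $p/n$. Assume $p/n\ne\theta$; if there is no puncture, no assumption is needed.

Now $h$ acts on a compact annulus, and $K$ is its entire Nielsen class associated with the lift $\tilde h$. This class has total index zero, because $h$ is homotopic to a rotation without fixed points. The index is constant along each $\hat f$-orbit, because $\hat f$ commutes with $h$. By Step 4, $K$ must contain at least two $\hat f$-orbits.

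**Step 6: projection to $S$.** Suppose $\tilde f^n\tilde x=T^p\tilde x$. The projection of $\tilde x$ to $S$ has some period $k$ dividing $n$, so $\tilde f^k\tilde x=\gamma\tilde x$ for some $\gamma\in G$. Then $\gamma^{n/k}=T^p$. The centralizer of $T^p$ is $\langle T\rangle$, so $\gamma=T^j$ and $p=jn/k$. Since $\gcd(p,n)=1$, we get $k=n$.

Suppose also that $\tilde f^n\tilde x'=T^{p'}\tilde x'$ with $p'>0$, and that $\tilde x$ and $\tilde x'$ project into the same $F$-orbit. Write $\tilde x'=\gamma\tilde f^i\tilde x$ with $\gamma\in G$. Then $T^{p'}=\gamma T^p\gamma^{-1}$. Comparing cyclically reduced lengths in $G$ gives $p'=p$, and then $\gamma\in\langle T\rangle$. So the two points project into the same $\hat f$-orbit.

Hence the orbits found for the $\Phi_q(n)$ fractions $p/n$ project to distinct $F$-orbits of period exactly $n$. The only possible exception to the doubled count is the denominator of $\theta$. ∎

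## 4. Proofs of Theorems A and B

### Proof of Theorem A

We first choose a maximal isotopy.

* On $S^2$, compose an isotopy from the identity to $F$ with Möbius maps so that it fixes three given fixed points of $F$. Then apply (Q2).
* On $T^2$, take the Hamiltonian isotopy and the contractible fixed point given by (Q1). Compose with translations so that this point is fixed throughout, and apply (Q2). The lift of $F$ is unchanged, so $\operatorname{rot}_I(\mu)=0$ still holds.
* In higher genus, take any maximal isotopy. Since $\chi(S)\ne0$, the Lefschetz–Nielsen theorem gives a fixed point whose trajectory is contractible in $S$. By maximality, $\operatorname{Fix}(I)\ne\emptyset$.

In all cases $1\in\operatorname{Per}(F)$. By (Q1) there is a smallest period $q>1$. Proposition 1 applies to any point of period $q$ and gives both counts. Since $\Phi_q(n)>0$ for $n>q$, the set of periods is as stated. ∎

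### Proof of Theorem B(1)

As above, choose a maximal isotopy with $\operatorname{Fix}(I)\ne\emptyset$, using the given fixed point on the torus. Suppose $\operatorname{Per}(F)\ne\{1\}$, and let $z$ have the smallest period $q>1$. If $\operatorname{rot}_I(z)\wedge\operatorname{rot}_I(\mu)=0$, then Proposition 1 gives the conclusions of Theorem A.

Otherwise there is a periodic point $z'$ with
$$\operatorname{rot}_I(z)\wedge\operatorname{rot}_I(z')\ne0 .\tag{4}$$
In genus at least two, this follows from (Q5), applied to the orbit of $z$ and a suitable ergodic component of $\mu$. On the torus it follows from (Q4), since the rotation set contains the non-degenerate triangle with vertices $0$, $\operatorname{rot}_I(z)$ and $\operatorname{rot}_I(\mu)$.

Let $P$ consist of the orbits of $z$ and $z'$ and one point of $\operatorname{Fix}(I)$. Let $f$ be the normal form of $F$ relative to $P$. By (Q6), it suffices to find an $f$-invariant pseudo-Anosov piece. Suppose there is none.

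Follow $I$ by the isotopy from $F$ to $f$ relative to $P$, and let $\tilde f$ be the resulting lift of $f$ to the universal cover of $S$. It commutes with deck transformations and has a fixed point. The orbits in $P$ keep their rotation vectors.

Let $R$ be the union of the reducing curves that are essential in $S$. Their homology classes span a subspace $L$ on which $\wedge$ vanishes.

The map $\tilde f$ preserves each lift of a curve of $R$, and each of its sides. In genus at least two, this is because it permutes the finitely many lifts with given endpoints at infinity and preserves their order. On the torus, it preserves the order of the parallel lifts and has a fixed point. Consequently $\tilde f$ preserves every lift $\tilde V$ of every component $V$ of $S\setminus R$.

If $V$ is an annulus, it follows that periodic orbits in $V$ have rotation vectors in $L$.

Otherwise, remove from $V$ the reducing annuli and the disks bounded by inessential reducing curves. What remains is a single $f$-invariant piece $V_0$, whose preimage $\tilde V_0\subset\tilde V$ is connected. By assumption $f^k=\mathrm{id}$ on $V_0$ for some $k\ge1$. So $\tilde f^k$ agrees on $\tilde V_0$ with a deck transformation $\gamma$, and it permutes the lifted disks as $\gamma$ does.

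In genus at least two, $\gamma$ commutes with the non-abelian group $\pi_1(V)$, so $\gamma=1$. On the torus we must have $V=T^2$, and $\gamma=1$ because $\tilde f$ has a fixed point. Thus all points of $P\cap V$ have rotation vector zero.

All orbits in $P$ therefore have rotation vectors in $L$, contradicting (4). ∎

### Proof of Theorem B(2)

Let $\mathcal A$ be the given set. Choose $N\ge2$ such that $\mathcal A$ contains every integer $n\ge N$, and put $c=1/(2N)$. We first work on $T^2=\mathbb R^2/\mathbb Z^2$.

Let $a:\mathbb R/\mathbb Z\to[-1,1]$ be smooth, onto, and zero near $c\mathbb Z$. Put $\sigma(x,y)=(x+a(y),y)$. For each $d\in\mathcal A$ with $d\le2N$, choose one $\sigma$-orbit on which $a=1/d$. Choose also a fixed point at which $a=-1$. Let $P$ be the union of these orbits, and let $D$ be a small closed rectangle inside $\{a=0\}$. Arrange that $P\cup D$ misses the circle $x=0$.

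Choose a smooth function $g$, vanishing near $x=0$, such that:

* $|\partial_xg|\le1$ everywhere;
* $\partial_xg=1$ exactly on $P\cup D$;
* $\partial_yg=0$ on $P\cup D$.

Such a $g$ is a sum of disjointly supported products $k(x)l(y)$, one for each component of $P\cup D$. Take $|k'|\le1$ and $0\le l\le1$, with $k'=1$ and $l=1$ exactly on the respective projections of that component.

The vector field $\xi=c\,(\partial_yg,\,1-\partial_xg)$ is divergence free and vanishes on $P\cup D$. Elsewhere its vertical component lies in $(0,1/N]$. Let $F$ be its time-one map followed by $\sigma$.

The set of periods on $P\cup D$ is exactly $\mathcal A\cap[1,2N]$. Any other periodic orbit rises by a positive integer during one period. Its period is therefore at least $N$, and so belongs to $\mathcal A$.

The rotation set of the natural lift contains $(\pm1,0)$, which come from $P$, and $(0,c)$, which comes from the orbit of $(0,0)$. So $(0,1/n)$ lies in its interior for every $n>2N$. By (Q4), some point satisfies $\tilde F^n(x)=x+(0,1)$. Its period is exactly $n$, since $(0,1)$ is primitive. Hence $\operatorname{Per}(F)=\mathcal A$.

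The natural isotopy from the identity to $F$ fixes $D$ pointwise. For higher genus, attach handles inside $D$ and extend by the identity. ∎

## 5. Opening all resonances

We replace the periodic circles of an integrable map, one at a time, by chains of pendulum islands. Each perturbation is itself integrable, so all periodic orbits can be listed.

Let $F$ be a smooth area-preserving diffeomorphism of a compact surface. A *band of period $d$* is an open annulus $B$ in the interior such that:

* $B,F(B),\dots,F^{d-1}(B)$ are disjoint and $F^d(B)=B$;
* $B$ has coordinates $(x,y)\in\mathbb R/\mathbb Z\times(y_-,y_+)$ in which the area form is $\pm dx\wedge dy$ and $F^d(x,y)=(x+\rho(y),y)$, with $\rho$ bounded and $\rho'$ nowhere zero.

The image $J$ of $\rho$ is the *interval* of the band. Each reduced fraction $p/m\in J$ gives one *resonant circle*, consisting of points of period $dm$. The band has no other periodic points.

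**Lemma 2.** *Let $p/m\in J$, and let $B_0\subset B$ be a sufficiently thin closed coordinate annulus around the corresponding resonant circle. There are arbitrarily $C^\infty$-small Hamiltonians supported in $B_0$ whose time-one map $\psi$ has the following property. For $F'=F\circ\psi$, the orbit of $B$ is the disjoint union of:*

* *two orbits of period $dm$, nondegenerate together with all their iterates;*
* *separatrices containing no periodic point;*
* *the orbits of two bands of period $d$, whose intervals are the components of $J\setminus\{p/m\}$;*
* *the orbit of one band of period $dm$, with interval $(0,\tau)$.*

*The number $\tau>0$ can be made arbitrarily small.*

**Proof.** After translating and possibly reflecting $y$, assume that $\rho(0)=p/m$, $\rho'>0$ and $B_0=\{|y|\le2\delta\}$. Let $\Psi_H^t$ denote the flow of $\dot x=\partial_yH$, $\dot y=-\partial_xH$. Put
$$H_0(y)=\int_0^y\big(\rho(s)-p/m\big)\,ds,\qquad R(x,y)=(x+p/m,y).$$
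Then $F^d=R\circ\Psi^1_{H_0}$ on $B$.

Choose a smooth $\kappa\ge0$, supported in $(-2\delta,2\delta)$ and equal to $1$ on $[-\delta,\delta]$. For small $\eta>0$ set
$$V(x)=1-\cos2\pi mx,\qquad H=H_0(y)+\eta\,\kappa(y)V(x),\qquad \psi=\Psi_{H_0}^{-1}\circ\Psi_H^1 .$$
The map $\psi$ is generated by $(H-H_0)\circ\Psi_{H_0}^t$, which is supported in $B_0$ and tends to $0$ in $C^\infty$ as $\eta\to0$. On $B$ we have $F'^{\,d}=R\circ\Psi_H^1$, and $R$ commutes with $\Psi_H^t$.

For small $\eta$, the derivative $\partial_yH$ has the sign of $y$, and $\{H\le2\eta\}\subset\{|y|<\delta\}$. The critical points of $H$ are $m$ minima and $m$ saddles on $y=0$. The level $H=2\eta$ consists of the saddles and their separatrices. It encloses $m$ disks, which $R$ permutes cyclically. The minima form one $F'$-orbit of period $dm$, and the saddles form a second, hyperbolic one.

*Outside the disks.* Above and below the separatrices, each level curve $H=E$ is a graph over $x$. Let $\mathcal T(E)$ be its period under the flow. In action-angle coordinates, $F'^{\,d}$ rotates this curve by $p/m\pm1/\mathcal T(E)$, with the sign of $y$.

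For curves contained in $|y|<\delta$,
$$\mathcal T(E)=\int_0^1\frac{dx}{|H_0'(y)|},\qquad \mathcal T'(E)=-\int_0^1\frac{H_0''(y)}{|H_0'(y)|^3}\,dx<0 .$$
For small $\eta$, the remaining curves in $B_0$ lie in $\delta/2\le|y|\le2\delta$. There $\mathcal T'$ is uniformly close to its negative value for $\eta=0$. Outside $B_0$ nothing has changed. Finally, $\mathcal T\to\infty$ at the separatrices. This gives the two bands of period $d$, with the stated intervals.

*Inside a disk.* Here $F'^{\,dm}=\Psi_H^m$. We show that the period $\mathcal T$ of the level curve $H=\eta e$, for $0<e<2$, has positive derivative in $e$.

By the Morse lemma, write $y=Y(v)$ with $H_0=v^2/2$ and $w=Y'>0$. Write $w(v)+w(-v)=2w(0)+v^2g(v)$ with $g$ smooth, and put $u=\sqrt{2(e-V(x))}$. On the level curve, $v=\pm\sqrt\eta\,u$ and $\dot x=v/w(v)$. Therefore
$$\sqrt\eta\;\mathcal T=2w(0)\,Q(e)+\eta\int u\,g(\sqrt\eta\,u)\,dx,\qquad Q(e)=\int\frac{dx}{u}.\tag{5}$$
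Both integrals are over the interval around the minimum on which $V<e$.

Since $\partial u/\partial e=1/u$ and $u$ vanishes at the endpoints, the $e$-derivative of the integral containing $g$ is
$$\int\frac{g(v)+vg'(v)}{u}\,dx,\qquad v=\sqrt\eta\,u .$$
Its absolute value is at most $CQ(e)$, with $C$ independent of $e$ and of small $\eta$.

The substitution $\sin\pi mx=\sqrt{e/2}\,\sin\vartheta$ gives the classical pendulum formula
$$Q(e)=\frac1{\pi m}\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{1-\frac e2\sin^2\vartheta}}=\frac1{2m}\sum_{j\ge0}a_j\Big(\frac e2\Big)^j,\qquad a_j=16^{-j}\binom{2j}{j}^2 .$$
Since
$$\frac{(j+1)a_{j+1}}{a_j}=\frac{(2j+1)^2}{4(j+1)}\ge\frac14,$$
we have $Q'\ge Q/8$. So (5) gives, for small $\eta$,
$$\sqrt\eta\;\frac{d\mathcal T}{de}\ge\Big(\frac{w(0)}4-C\eta\Big)Q(e)>0 .$$

The rotation number $m/\mathcal T$ of $F'^{\,dm}$ therefore decreases, with non-zero derivative, from $\tau=m^2\sqrt{\eta\rho'(0)}$ at the centre to $0$ at the separatrices. So the punctured disk is a band of period $dm$ with interval $(0,\tau)$. Choosing $\eta$ so that $\tau$ is irrational makes all iterates of the central orbit nondegenerate. ∎

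**Proposition 3.** *Let $F_0$ have disjoint bands $B_1,\dots,B_r$ of period $1$, with intervals $J_1,\dots,J_r$, and let $\varepsilon>0$. There is a smooth area-preserving diffeomorphism $F$, arbitrarily $C^\infty$-close to $F_0$, with the following properties.*

1. *Outside $\bigcup B_i$, the maps $F$ and $F_0$ agree together with all derivatives.*
2. *All periodic orbits in $\bigcup B_i$, and their iterates, are nondegenerate.*
3. *The number $M_n$ of orbits of period $n$ in $\bigcup B_i$ satisfies*
$$0\le M_n-2\sum_i\Phi(n,J_i)\le\varepsilon\varphi(n).$$
*If no $J_i$ contains an integer, this difference is zero for every prime $n$.*
4. *Suppose $F_0$ is the time-one map of a Hamiltonian $G_0$ whose flow preserves each $B_i$. Then $F$ is generated by $G_0+\sum_{j\ge1}G_j$, where each $G_j$ is compactly supported in $\mathbb R/\mathbb Z\times\bigcup B_i$. The $G_j$ can be chosen successively as $C^\infty$-small as desired.*

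**Proof.** We construct $F_j=F_{j-1}\circ\psi_j$ inductively. At each stage, $\bigcup B_i$ is a finite disjoint union of orbits of bands, nondegenerate periodic orbits, and separatrices. At step $j$, apply Lemma 2 to a resonant circle whose period $n_j$ is smallest. Let $(0,\tau_j)$, with $\tau_j<1$, be the interval of the new inner band.

At each stage there are finitely many resonant circles of any given period. Step $j$ removes one orbit of resonant circles of period $n_j$. It keeps all the other rotation numbers of the band being split, and the inner band has only periods at least $2n_j$. Hence $n_j\to\infty$, and every resonance is eventually treated, exactly once.

We impose three conditions at step $j$.

(i) The perturbation is so small that the maps $F_j$ converge in $C^\infty$ to a diffeomorphism $F$ as close to $F_0$ as desired.

(ii) $\Phi(m,(0,\tau_j))\le2^{-j-1}\varepsilon\,\varphi(m)$ for all $m\ge1$. By (1), a small $\tau_j$ achieves this for all $m$ beyond some $m_0$. Decreasing $\tau_j$ below $1/m_0$ deals with the remaining $m$.

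(iii) For all points $x$ and all $1\le k<n_j$,
$$d(F_j^kx,x)\ge(1-2^{-j})\,d(F_{j-1}^kx,x).$$
To arrange this, take $B_0$ so thin that its orbit $Z_j$ contains no fixed point of $F_{j-1}^k$ for these $k$. The compact set $Z_j$ is invariant under both maps, and they agree outside it. On $Z_j$ the inequality holds once $\eta$ is small enough.

Fix $k$, and choose $j$ such that $n_i>k$ for all $i>j$. Since $\prod_{i\ge1}(1-2^{-i})>0$, condition (iii) gives $\operatorname{Fix}(F^k)\subset\operatorname{Fix}(F_j^k)$. The map $F_j$ has no resonant circle of period at most $k$. So every periodic orbit of $F$ in $\bigcup B_i$ is one of the two orbits created at some step.

Conversely, each created orbit misses all later sets $Z_i$. It is therefore an orbit of $F$, with unchanged derivative. This proves 2. Property 1 holds because every $Z_j$ is a compact subset of $\bigcup B_i$.

Counting the created orbits gives
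$$M_n=2\sum_i\Phi(n,J_i)+2\sum_{j:\;n_j\mid n}\Phi\big(n/n_j,(0,\tau_j)\big).$$
By (ii) and the inequality $\varphi(n/n_j)\le\varphi(n)$, the last term is at most $\varepsilon\varphi(n)$. If no $J_i$ contains an integer, then every $n_j\ge2$. Since $\Phi(1,(0,\tau_j))=0$, the last term then vanishes for prime $n$. This proves 3.

For 4, reparametrize time so that the Hamiltonian generating $\psi_j$ vanishes near $t=0$ and $t=1$. The composition formula for Hamiltonian flows shows that passing from $F_{j-1}$ to $F_j$ adds a term $G_j$ with the stated support. This term tends to $0$ in $C^\infty$ as $\eta\to0$. ∎

By (1) and the estimate $\sum_{n\le L}\varphi(n)\sim3L^2/\pi^2$, property 3 implies that $\sum_{n\le L}M_n$ lies between two positive multiples of $L^2$ for large $L$.

### Proof of Theorem C

**Part 1.** In a Darboux disk in $S$, let $F_0$ rotate the circle of radius $r$ by $\rho(r)$ turns. Choose $\rho$ smooth, with $\rho=1/q$ for $r\le r_0$, $\rho'<0$ on $(r_0,r_1)$, and $\rho=0$ for $r\ge r_1$. Extend $F_0$ by the identity. It is generated by a radial Hamiltonian, and $\{r_0<r<r_1\}$ is a band with interval $(0,1/q)$.

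Apply Proposition 3. The periods outside the band are $1$ and $q$, and there are infinitely many fixed points. All periods inside the band exceed $q$. Property 3 gives the stated counts.

**Part 2.** Approximate $\rho$ by a function with finitely many critical points whose critical values and boundary values are irrational. The critical circles and boundary circles then contain no periodic points. Their complement is a finite union of bands, to which Proposition 3 applies.

**Part 3, closed surfaces.** By Moser's theorem we may assume that the area form is real analytic. Take a real-analytic Morse function $G$ with at least three critical points. Remove the components of its level sets that contain critical points. This leaves finitely many annuli foliated by closed orbits of the flow of $G$, and each annulus has at least one end at a saddle level.

On each annulus the period function $\mathcal T(E)$ is analytic, and it extends analytically to an end at an extremum. At a saddle end $E_0$ it has the classical form $-a(E)\log|E-E_0|+b(E)$, with $a,b$ smooth and $a(E_0)>0$. So $\mathcal T'\ne0$ near that end. It follows that $\mathcal T$ has finitely many critical points.

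Cut the annuli along the corresponding circles. Choose $t>0$ so that the time-$t$ map has irrational rotation number on these circles and at the extrema. The cut annuli are bands for this map. Its only periodic points outside them are the critical points of $G$, which are nondegenerate for all iterates. Proposition 3 gives the required diffeomorphism.

**Part 3, the Reeb flow.** In $\mathbb C^2$, write $z_1=\sqrt{r/\pi}\,e^{2\pi it}$ and $s=\pi|z_2|^2$. On a hypersurface $r=G(t,z_2)$, the characteristics away from $z_1=0$ are the trajectories of the Hamiltonian $G$, with $t$ as time.

Take $G_0=1-as-bs^2$ on the disk $\{G_0\ge0\}$, where $a,b>0$ and both $a$ and $a'=\sqrt{a^2+4b}$ are irrational. The resulting hypersurface is strictly convex. The punctured open disk is a band for the time-one map, with interval $(a,a')$ up to sign. The closed characteristics $z_2=0$ and $z_1=0$ have transverse rotation numbers $a$ and $1/a'$. So they are nondegenerate, together with their iterates.

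Apply Proposition 3. Each $G_j$ changes the hypersurface in a compact set disjoint from these two circles. If the $G_j$ are chosen small enough, the hypersurfaces converge in $C^\infty$ to a strictly convex one, tangent to infinite order to the original along both circles.

On the original hypersurface, the derivative of $t$ along the Reeb field lies between two positive constants. For small enough $G_j$ this remains true in the limit. The closed Reeb orbits other than $z_1=0$ then correspond to the periodic orbits of $F$ in the open disk, and an orbit of period $n$ has Reeb period between two fixed positive multiples of $n$. So the Reeb flow has exactly quadratic growth. ∎
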